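# Mean Field Games of Controls with vanishing noise: the limits of closed-loop Nash equilibria

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all limits of closed-loop approximate Nash equilibria of $N$-player games whose idiosyncratic volatility $\sigma_N$ tends to zero. The players choose their velocities in a compact convex set $U$ and interact through the empirical distribution of states and controls. A common noise is allowed, and neither monotonicity nor separability is assumed. The set of limits depends on the noise only through $\kappa=\lim\sigma_N^2\log N$. It consists exactly of the measure-valued control rules along which a player's expected remaining cost stays below the value of an auxiliary zero-sum game. In that game the player may disobey until his disobedience has energy $\kappa$, and then faces the whole population. For $\kappa=0$ this is a folk theorem. For $\kappa\ge T\operatorname{diam}(U)^2/2$ the limits are exactly the solutions of the first-order mean field game, and this constant is optimal. In between lies a new one-parameter family of limit problems.

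## 1 Introduction

Mean field games (MFG), introduced by Lasry and Lions [22] and by Huang, Malhamé and Caines [15], are meant to describe the Nash equilibria of large symmetric games. For open-loop strategies this description is well understood. Approximate equilibria accumulate exactly at weak MFG solutions (Lacker [19], see also Fischer [11]). Djete [7] obtained the corresponding result for interactions through the controls, using measure-valued solutions, under separability and non-degeneracy conditions.

With closed-loop strategies the players can react to a deviation. Convergence was proved by Cardaliaguet, Delarue, Lasry and Lions [3] under monotonicity, and without it by Lacker [20], Lacker and Le Flem [21] and Djete [8]. Jackson and Mészáros [16] treat non-separable, displacement monotone games of controls. All these results use a fixed non-degenerate idiosyncratic noise, so they leave out first-order MFG. For the latter, Fischer and Silva [12] consider strategies which do not observe the other players, and Cirant, Jackson and Redaelli [6] let the noise vanish under displacement monotonicity. In the opposite direction, Cardaliaguet and Rainer [4] show in an ergodic game that players who can identify a deviation may sustain other limits.

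The goal of this paper is to find all closed-loop limits when the noise vanishes, at any speed. In the game of Section 2.1, player $i$ observes the past of all states and of the common noise $B$. He controls
$$dX^i_t=\alpha^i_t\,dt+\sigma_N\,dW^i_t,\qquad \alpha^i_t\in U,$$
and minimizes
$$\mathbb E\Big[\int_0^TL(B_t,X^i_t,m^N_t,\alpha^i_t)\,dt+g(B_T,X^i_T,\mu^N_T)\Big],\qquad m^N_t=\frac1N\sum_j\delta_{(X^j_t,\alpha^j_t)},\quad \mu^N_t=\frac1N\sum_j\delta_{X^j_t}.$$

Suppose that $\sigma_N^2\log N\to\kappa$. If a player uses $b$ when his strategy prescribes $a$, call $\frac12\int|b-a|^2dt$ the energy of his disobedience. Among $N$ obedient players, noise alone produces apparent disobedience of any energy below $\kappa$. The population therefore cannot react to such a deviation, but it can punish a larger one. There is a second effect. A player's own prescription can react to very small deviations, and can order him to do something costly. He must then comply or spend energy.

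This leads to a zero-sum game between the player and his prescriptions, with value $V^\kappa$. For a deterministic flow $(m_t)$ without common noise, its formal Isaacs equation is
$$\max\Big\{-\partial_tV-\max_{a\in U}\min_{b\in U}\Big[L(x,m_t,b)+b\cdot\nabla_xV-\tfrac12|b-a|^2\partial_\kappa V\Big],\;V-\Pi_t(x,\mu_t)\Big\}=0 .$$
Here $\Pi$ is the largest cost that the population can force on one player, and it is paid when the energy runs out. We prove that the limits of approximate equilibria are exactly the control rules satisfying
$$\text{expected remaining cost at time }t\ \le\ V^\kappa_t(X_t).$$
As a consequence, the first-order MFG describes the closed-loop limits for all costs if and only if
$$\liminf_{N\to\infty}\sigma_N^2\log N\ \ge\ \tfrac12\,T\operatorname{diam}(U)^2 .$$

Several ideas come from earlier work.

- That noise makes most players negligible is a theme of Green [14] and of Fudenberg, Levine and Pesendorfer [13]. Sugaya and Wolitzky [24] study the trade-off between population size, patience and monitoring in repeated games.
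- Averaging Girsanov densities over the deviating player is due to Lacker [20]. The level $\log N$ is the familiar boundary for detecting a very sparse signal [9].
- The statistical tests in our converse are in the spirit of Radner [23].
- We use Markov chain approximations [18] as guides, in the sense of Krasovskii and Subbotin [17] and Averboukh [1].

To our knowledge, the limit problems for finite $\kappa$, the two-sided characterization and the critical constant are new.

The scope is as follows. The drift equals the control, and the volatility is isotropic and uncontrolled. The limit theorem applies in particular to exact equilibria. The converse, like those of [7, 8, 19, 21], produces approximate equilibria. Their threats need not be subgame perfect.

Section 2 gives the setup and the results. Section 3 proves the limit theorem and its converse. Section 4 treats the critical constant.

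**Notations.** Let $\mathbb T=\mathbb R^d/\mathbb Z^d$. Paths in $\mathbb T$ are lifted to $\mathbb R^d$ when we take increments. For a compact metric space $E$, the set $\mathcal P(E)$ of probability measures carries the $1$-Wasserstein distance $\mathcal W$. We write $\mathbb M(E)$ for the compact space of measures $q_t(de)dt$ on $[0,T]\times E$ with $q_t\in\mathcal P(E)$. For $y\in\mathbb T^n$ and $a\in U^n$, put $\mu_y=\frac1n\sum_j\delta_{y_j}$ and $m_{y,a}=\frac1n\sum_j\delta_{(y_j,a_j)}$. Filtrations are given their usual augmentation. Constants $C$ depend only on $d,\ell,T,U,L,g$, and further dependence is shown by subscripts.

## 2 Mean field games of controls with vanishing noise: Setup and main results

Fix $T>0$, integers $d\ge1$ and $\ell\ge0$, and $\nu\in\mathcal P(\mathbb T)$. Put $M=\mathcal P(\mathbb T\times U)$. The following assumption is in force throughout.

**Assumption 2.1.**

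(i) $U\subset\mathbb R^d$ is compact and convex, with diameter $D>0$.

(ii) $L:\mathbb R^\ell\times\mathbb T\times M\times U\to\mathbb R$ and $g:\mathbb R^\ell\times\mathbb T\times\mathcal P(\mathbb T)\to\mathbb R$ are bounded and Lipschitz, and $L$ is convex in its last variable.

(iii) $\sigma_N>0$ and $\sigma_N\to0$.

We write $L_t=L(B_t,\cdot)$ and $g_T=g(B_T,\cdot)$. An additive common noise $\sigma_0\,dB_t$ in the dynamics, as in [7], is covered by the change of variable $X\mapsto X-\sigma_0B$.

### 2.1 The $N$-player game

Under a probability $\mathbb P^0$, let $\xi^1,\dots,\xi^N$ have law $\nu$ and let $\overline W^1,\dots,\overline W^N,B$ be Brownian motions, all independent. Put $X^i=\xi^i+\sigma_N\overline W^i$, and let $\mathbb H$ be the filtration of $(X^1,\dots,X^N,B)$.

A closed-loop strategy is a $U$-valued $\mathbb H$-progressive process. A profile $\alpha=(\alpha^1,\dots,\alpha^N)$ defines a probability $\mathbb P^\alpha$, whose density is the stochastic exponential of $\sigma_N^{-1}\sum_i\int\alpha^i\cdot d\overline W^i$. Under $\mathbb P^\alpha$ we have $dX^i=\alpha^idt+\sigma_NdW^i$, where $(W^1,\dots,W^N,B)$ is a Brownian motion.

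Let $J_i[\alpha]$ be the expected cost displayed in the introduction, computed under $\mathbb P^\alpha$. The regret of player $i$ is
$$\varepsilon_i[\alpha]=J_i[\alpha]-\inf_\beta J_i[\alpha^{-i},\beta].$$
A sequence $(\alpha^N)$ is a *sequence of approximate Nash equilibria* if $\frac1N\sum_i\varepsilon_i[\alpha^N]\to0$. The outcome of a profile is
$$\mathrm P^N[\alpha]=\mathbb P^\alpha\circ\big(\mu^N,\delta_{m^N_t}(dm)dt,B\big)^{-1},$$
a law on $C([0,T];\mathcal P(\mathbb T))\times\mathbb M(M)\times C([0,T];\mathbb R^\ell)$.

### 2.2 The limit problems

#### 2.2.1 Measure-valued control rules

As in [7], oscillations in time of $m^N$ are recorded by an element $\Lambda$ of $\mathbb M(M)$. Since $L$ is not separable, we also record the joint oscillations of $m^N$ and of one player's control.

**Definition 2.2.** A *measure-valued control rule* is a probability space with filtrations $\mathbb G\subset\mathbb F$ and variables $(B,\Lambda,\xi,Q)$ such that:

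1. $B$ is a $\mathbb G$-Brownian motion and $\Lambda$ is $\mathbb G$-progressive with values in $\mathcal P(M)$. For each $t$, $\mathcal F_t$ and $\mathcal G_T$ are conditionally independent given $\mathcal G_t$.
2. $\xi$ is $\mathcal F_0$-measurable and $\mathcal L(\xi|\mathcal G_T)=\nu$. The process $Q$ is $\mathbb F$-progressive with values in $\mathcal P(M\times U)$, and its first marginal is $\Lambda$.
3. With $X_t=\xi+\int_0^t\int a\,Q_s(dm,da)ds$, for every bounded Borel $\psi$,
$$\mathbb E\Big[\int_0^T\!\!\int\psi(t,m,X_t,a)Q_t(dm,da)dt\,\Big|\,\mathcal G_T\Big]=\int_0^T\!\!\int\langle\psi(t,m,\cdot),m\rangle\Lambda_t(dm)dt.\tag{2.1}$$

Put $\mu_t=\mathcal L(X_t|\mathcal G_T)$. This process is $\mathbb G$-adapted and $C$-Lipschitz in $t$. The remaining cost is
$$\mathcal J_t=\int_t^T\!\!\int L_s(X_s,m,a)Q_s(dm,da)ds+g_T(X_T,\mu_T).$$

For a $U$-valued progressive function $b(s,m)$, let $X^b_s=x+\int_t^s\int b(r,m)\Lambda_r(dm)dr$ and
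$$\mathcal J^b_t(x)=\int_t^T\!\!\int L_s(X^b_s,m,b(s,m))\Lambda_s(dm)ds+g_T(X^b_T,\mu_T).$$
A control rule is an *MFG solution* if $\mathbb E\mathcal J_0\le\mathbb E\mathcal J^b_0(\xi)$ for all $\mathbb F$-progressive $b$. When $L$ is separable as in [7], Jensen's inequality shows that $b$ need not depend on $m$, and this is the usual optimality condition.

#### 2.2.2 The value of a deviation

We define the two values through monotone finite difference schemes. On the lattice $\mathbb T_n=(\frac1n\mathbb Z)^d/\mathbb Z^d$, put
$$\nabla_bf(x)=n\sum_{l=1}^d|b_l|\big(f(x+\operatorname{sgn}(b_l)e_l/n)-f(x)\big).$$
Equations (2.2) and (2.3) below are finite backward systems with Lipschitz drivers, of the type considered in [10]. By Picard iteration, each has a unique bounded càdlàg solution.

*Punishment.* One player at $x\in\mathbb T_n$ faces $n$ opponents at $y\in(\mathbb T_n)^n$:
$$\pi^n_t(x,y)=\mathbb E\Big[g_T(x,\mu_y)+\int_t^T\max_{a\in U^n}\min_{b\in U}\Big\{L_s(x,m_{y,a},b)+\Big(\nabla^x_b+\sum_j\nabla^{y_j}_{a_j}\Big)\pi^n_s(x,y)\Big\}ds\,\Big|\,\mathcal G_t\Big].\tag{2.2}$$
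The solution has the form $\pi^n(t,B_t,x,y)$. It is the same in every filtration in which $B$ is a Brownian motion.

**Proposition 2.3.** There is a bounded function $\Pi(t,w,x,\mu)$, Lipschitz in $(w,x,\mu)$ and $\frac12$-Hölder in $t$, such that
$$\sup_{t,x,y}|\pi^n(t,w,x,y)-\Pi(t,w,x,\mu_y)|\to0$$
locally uniformly in $w$. Moreover $\pi^n(t,w,x,y)\le\Pi(t,w,x,\mu_y)+Cn^{-1/2}$.

We write $\Pi_t=\Pi(t,B_t,\cdot)$.

*Disobedience.* Here the player has $k$ units of energy, each of size $1/n$. Put $v^n_t(x,0)=\Pi_t(x,\mu_t)$ and, for $k\ge1$,
$$v^n_t(x,k)=\mathbb E\Big[g_T(x,\mu_T)+\int_t^T\!\!\int H_s(v^n_s,x,k,m)\Lambda_s(dm)ds\,\Big|\,\mathcal G_t\Big],\tag{2.3}$$
where
$$H_s(v,x,k,m)=\max_{a\in U}\min_{b\in U}\Gamma_s(a,b)-n\big(v(x,k)-v(x,0)\big)^+,$$
$$\Gamma_s(a,b)=L_s(x,m,b)+\nabla_bv(x,k)+\tfrac n2|b-a|^2\big(v(x,k-1)-v(x,k)\big).$$
For $k=\infty$ we use $H_s=\min_b\{L_s(x,m,b)+\nabla_bv(x,\infty)\}$. We extend $v^n$ to $x\in\mathbb T$ by multilinear interpolation.

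**Proposition 2.4.** Fix a control rule, and let $\kappa_c=TD^2/2$.

(i) For every $\kappa\in[0,\infty]$, the limit $V^\kappa_t(x)=\lim_nv^n_t(x,\lceil n\kappa\rceil)$ exists uniformly in $(t,x,\omega)$, outside a null set. It is $C$-Lipschitz in $x$. The map $\kappa\mapsto V^\kappa$ is non-increasing on $[0,\infty)$ and continuous on $(0,\infty)$ for the uniform norm.

(ii) $V^\infty_t(x)=\operatorname{ess\,inf}_b\mathbb E[\mathcal J^b_t(x)|\mathcal G_t]$, where $b$ ranges over $\mathbb G$-progressive functions. For $\kappa\ge\kappa_c$ we have $V^\kappa\le V^\infty$.

**Definition 2.5.** A control rule is a *$\kappa$-solution* if, for almost every $t$,
$$\mathbb E[\mathcal J_t|\mathcal F_t]\le V^\kappa_t(X_t)\quad\text{a.s.}\tag{2.4}$$
We denote by $\mathcal S_\kappa$ the set of laws of $(\mu,\Lambda,B)$ under $\kappa$-solutions.

### 2.3 Main limit results

**Theorem 2.6 (Limit Theorem).** Let $\kappa\in[0,\infty]$ and $\liminf\sigma_N^2\log N\ge\kappa$. For every sequence $(\alpha^N)$ of approximate Nash equilibria, $(\mathrm P^N[\alpha^N])$ is relatively compact and its limit points belong to $\mathcal S_\kappa$.

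**Theorem 2.7 (Converse Limit Theorem).** Let $\kappa\in[0,\infty]$ and $\limsup\sigma_N^2\log N\le\kappa$. For every $\mathrm P\in\mathcal S_\kappa$ there are closed-loop profiles $\alpha^N$ such that
$$\max_i\varepsilon_i[\alpha^N]\to0\qquad\text{and}\qquad\mathrm P^N[\alpha^N]\to\mathrm P.$$

Both theorems also hold along subsequences, with the same proofs.

**Corollary 2.8.** If $\sigma_N^2\log N\to\kappa$, the set of limits of closed-loop approximate Nash equilibria is exactly $\mathcal S_\kappa$.

For $\kappa=0$, condition (2.4) reads $\mathbb E[\mathcal J_t|\mathcal F_t]\le\Pi_t(X_t,\mu_t)$. Thus, when the noise is $o((\log N)^{-1/2})$, every feasible behaviour which is individually rational at all times is a limit. The next theorem describes the other end of the family.

**Theorem 2.9 (Critical noise).**

(i) The $\infty$-solutions are the MFG solutions. The sets $\mathcal S_\kappa$ are non-increasing in $\kappa\in[0,\infty]$, and $\mathcal S_\kappa=\mathcal S_\infty$ for $\kappa\ge\kappa_c$.

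(ii) For every $U$, $T$ and $\nu$, there are costs for which $\kappa\mapsto\mathcal S_\kappa$ is strictly decreasing on $[0,\kappa_c]$.

(iii) The following are equivalent:

- for all costs $(L,g)$, every limit point of every sequence of approximate Nash equilibria is the law of an MFG solution;
- $\liminf\sigma_N^2\log N\ge TD^2/2$.

These theorems identify the set of limits and do not assert that it is non-empty. For the existence of weak MFG solutions when only the states interact, see [5].

### 2.4 A particular case

Let $a_0,a_1\in U$ satisfy $|a_1-a_0|=D$, and define the effort
$$u(a)=(a-a_0)\cdot(a_1-a_0)/D^2\in[0,1].$$
Take $g=0$ and $L=u(a)+\chi(\langle u,m\rangle)$, where $\chi$ is Lipschitz. Effort is costly and the interaction is a pure externality, so in the MFG everybody plays $a_0$.

**Proposition 2.10.** Consider the rule in which everybody plays $a_0+z_t(a_1-a_0)$. Assume that $z:[0,T]\to[0,1]$ is deterministic and Borel, and that $\chi(z_t)\le\chi(1)-1$ for all $t$. For $\kappa<\infty$, this rule is a $\kappa$-solution if and only if
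$$\int_t^Tz_s\,ds\le\Big(T-t-\frac{\sqrt{2\kappa(T-t)}}D\Big)^+\quad\text{for all }t.\tag{2.5}$$

**Remark 2.11.** The results also apply to unit volatility over a long horizon. Consider a time-averaged cost over $[0,T_N]$, with $T_N\to\infty$, which depends only on the player's control and on the law of the controls. Rescaling $X_t$ into $X_{T_Nt}/T_N$ gives our model with $T=1$ and $\sigma_N^2=1/T_N$. The example above is of this type. Hence the MFG describes the limits for all such costs if and only if $\limsup T_N/\log N\le2/D^2$.

## 3 Proof of main results

### 3.1 Technical lemmas

The schemes are dynamic programming equations for the following chains.

- A lattice point $x$ *driven by* $b$ jumps by $\operatorname{sgn}(b_l)e_l/n$ at rate $n|b_l|$, for each $l$.
- A counter $k$ *driven by* $(a,b)$ decreases by one at rate $\frac n2|b-a|^2$. It may also *surrender*, that is jump to $0$, at a chosen rate in $[0,n]$. An infinite counter never moves.

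The *exit time* of $Z=(x,k)$ is the first time at which $k=0$, or $T$ if there is none. When controls depend on $m$, rates and time integrals are averaged against $\Lambda_s(dm)$.

Jumps are obtained by thinning Poisson measures independent of all other variables. The rates are bounded, so the controls may depend on the current states of the chains. Maximizers and minimizers are always chosen as Borel functions of their arguments.

Start the chain at a stopping time $t$, and let $c_s$ be the number of unit decrements of the counter since $t$. Up to the exit time,
$$x_s-x_t-\int_t^sb\,dr\qquad\text{and}\qquad\frac{c_s}n-\frac12\int_t^s|b-a|^2dr\tag{3.1}$$
are martingales with conditional variance at most $C/n$.

Let $F_s(z)$ be the driver of (2.3) at the state $z$. Then $\mathsf M_s(z)=v^n_s(z)+\int_0^sF_r(z)dr$ is a bounded $\mathbb G$-martingale, and it has no common jump with $Z$. If $\mathcal A$ is the generator of $Z$, then up to the exit time
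$$dv^n_s(Z_s)=(\mathcal A_sv^n_s-F_s)(Z_s)\,ds+d\mathsf M_s(Z_{s-})+\text{compensated jumps of the chain}.\tag{3.2}$$

The *optimal prescription* is a maximizer of $a\mapsto\min_b\Gamma_s(a,b)$ at the current state. The *optimal reply* to $a$ uses a minimizer of $\Gamma_s(a,\cdot)$, and surrenders at rate $n$ exactly when $v^n_s(x,k)>v^n_s(x,0)$.

**Lemma 3.1.** Work in a filtration in which $\mathbb G$-martingales remain martingales. Up to the exit time, the process
$$v^n_s(Z_s)+\int_t^sL_r(x_r,m,b)\,dr$$
is a submartingale under the optimal prescription, whatever the reply. It is a supermartingale under the optimal reply, whatever the prescription. The same holds for $\pi^n$, with $x$ driven by $b$ and each $y_j$ driven by $a_j$.

*Proof.* By (3.2), the drift of the process is $L+\mathcal Av^n-F$. By the definition of $H$, it is non-negative in the first case and non-positive in the second. The proof for $\pi^n$ is identical. ∎

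In particular $|\pi^n_t|$ and $|v^n_t|$ are at most $\|g\|_\infty+(T-t)\|L\|_\infty$.

*Proof of Proposition 2.3.* For $y\in\mathbb T^n$ and $y'\in\mathbb T^{n'}$, put
$$\Delta(y',y)=\min_{j}\Big\{\frac1{n'}\sum_{l\le n'}|y'_l-y_{j(l)}|+\sum_{r\le n}\Big|\frac{\#j^{-1}(r)}{n'}-\frac1n\Big|\Big\},$$
where $j$ ranges over maps $\{1,\dots,n'\}\to\{1,\dots,n\}$. Drawing the $j(l)$ independently from an optimal coupling gives
$$\Delta(y',y)\le\mathcal W(\mu_{y'},\mu_y)+\sqrt{n/n'}.\tag{3.3}$$
If $n=n'$, an optimal permutation removes the last term.

Run the games $n$ and $n'$ together from time $t$, with the same increments of $B$. The opponents in the first game use their optimal controls $a$. In the second game, opponent $l$ uses $a_{j(l)}$, where $j$ attains $\Delta(y',y)$. In both games, the single player uses the optimal reply of the second game. By (3.1), distances between matched points change only by martingales. Lemma 3.1 gives
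$$\pi^n(t,w,x,y)\le\pi^{n'}(t,w',x',y')+C\big(|w-w'|+|x-x'|+\Delta(y',y)+n^{-1/2}+n'^{-1/2}\big).\tag{3.4}$$

With $n=n'$, this shows that $\pi^n$ is $C$-Lipschitz in $(w,x,\mu_y)$ up to an error $Cn^{-1/2}$. Applying Lemma 3.1 on $[t,t']$ then gives
$$|\pi^n(t,\cdot)-\pi^n(t',\cdot)|\le C(|t-t'|^{1/2}+n^{-1/2}).$$

Now take $x^n\to x$ and $\mu_{y^n}\to\mu$. Letting $n'\to\infty$ and then $n\to\infty$ in (3.4) shows that the upper limit of $\pi^n(t,w,x^n,y^n)$ is at most its lower limit. Call the limit $\Pi(t,w,x,\mu)$. The preceding estimates show that it does not depend on the approximating sequence. They also give its regularity and the locally uniform convergence. Letting only $n'\to\infty$ in (3.4) gives the last assertion. ∎

*Proof of Proposition 2.4.* (i) First, for finite $k$,
$$v^n_t(x,k)\le\Pi_t(x,\mu_t)+Cn^{-1/2}.\tag{3.5}$$
To see this, answer the optimal prescription by $b=a$ and surrender at rate $n$. The exit occurs within a mean time $1/n$. Then use Lemma 3.1 and the regularity of $\Pi$ and $\mu$.

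Let $\kappa,\kappa'\in(0,\infty)$ and $\lambda\in(0,1)$ satisfy $(1-\lambda)^2\kappa<\kappa'$. Start a chain $Z$ for the scheme $n$ at $(x,\lceil n\kappa\rceil)$, and a chain $Z'$ for the scheme $n'$ at $(x',\lceil n'\kappa'\rceil)$. Let $a$ be the optimal prescription for $Z'$. Drive $Z$ by $a$ and its optimal reply $b$. Drive $Z'$ by $a$ and $b'=a+(1-\lambda)(b-a)$, without surrender. Stop at the first exit of either chain.

By (3.1), the energy of $(a,b')$ is at most $(1-\lambda)^2\kappa$ plus a term of order $n^{-1/2}$ in $L^2$. Hence the conditional probability that the counter of $Z'$ reaches $0$ tends to zero, uniformly, as $n,n'\to\infty$. The two positions stay within $|x-x'|+C\lambda+o(1)$ in mean. Use Lemma 3.1 for both chains, and (3.5) for $Z'$ at the stopping time. We get
$$v^{n'}_t(x',\lceil n'\kappa'\rceil)\le v^n_t(x,\lceil n\kappa\rceil)+C(\lambda+|x-x'|)+o(1),$$
with a deterministic $o(1)$.

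Taking $\kappa'=\kappa$ and $\lambda$ small gives uniform convergence and the Lipschitz bound. Taking $\kappa'>\kappa$ gives monotonicity, and taking $\kappa'<\kappa$ gives continuity. Finally $V^0_t=\Pi_t(\cdot,\mu_t)$, and $V^\kappa\le V^0$ by (3.5).

(ii) Let $k=\infty$. Driving the chain by a given $b$ yields
$$v^n_t(x,\infty)\le\mathbb E[\mathcal J^b_t(x)|\mathcal G_t]+Cn^{-1/2}.$$
The optimal reply satisfies the reverse inequality up to $Cn^{-1/2}$, and it is $\mathbb G$-progressive once the Poisson measures are frozen. This proves the convergence for $\kappa=\infty$ and the formula.

Any pair $(a,b)$ has energy at most $\kappa_c$. For $\kappa>\kappa_c$, answer the optimal prescription by a given $b$, without surrender. The counter stays positive with probability tending to one, so $V^\kappa\le V^\infty$. The case $\kappa=\kappa_c$ follows by continuity. ∎

### 3.2 Limit of Nash equilibria

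**Idea of the proof.** We solve (2.3) in the environment created by the $N$-player profile itself, and let a player follow its optimal reply. His likelihood ratio is unbounded as $N\to\infty$, but it stays below a power of $N$ smaller than one. This is enough for the martingale part of the scheme to remain almost a martingale, on average over the deviating player.

Fix $\kappa<\infty$ with $\liminf\sigma_N^2\log N\ge\kappa$, and profiles $\alpha=\alpha^N$. Write $\sigma=\sigma_N$ and $\mathbb P=\mathbb P^\alpha$. Let $v^{N,n}$ solve (2.3) under $\mathbb P$, with $(\mathbb H,\mu^N,\delta_{m^N})$ in place of $(\mathbb G,\mu,\Lambda)$, for $k\le K:=\lceil n\kappa\rceil$. Let $\mathcal J^i_t$ be the realized cost of player $i$ after time $t$. Constants with subscripts may also depend on $\kappa$.

**Proposition 3.2.** For every $n$ and $\lambda\in(0,\frac12)$,
$$\limsup_{N\to\infty}\ \sup_t\frac1N\sum_i\Big\{\mathbb E\big(\mathbb E[\mathcal J^i_t|\mathcal H_t]-v^{N,n}_t(X^i_t,K)\big)^+-\varepsilon_i[\alpha]\Big\}\le C\lambda+C_\lambda n^{-1/2}.$$

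*Proof.* *Step 1: the deviation.* Fix $t$ and $i$. Let $A_i\in\mathcal H_t$ be the event on which the positive part is non-zero. Before $t$, and outside $A_i$, the player follows $\alpha^i$.

On $A_i$, he starts a chain $Z$ at $(x_t,K)$, where $x_t$ is a random rounding of $X^i_t$ with the interpolation weights. He drives $Z$ by the prescription $\alpha^i$ and the optimal reply $b$. This reply is computed from $v^{N,n}$ and from the empirical measure $m^N$ of the prescribed controls, both of which are functionals of the observed history. He actually plays
$$\beta=\alpha^i+(1-\lambda)(b-\alpha^i).$$
Let $\mathbb Q^i$ be the law under the deviation and $R^i$ its density process with respect to $\mathbb P$. This phase ends at the time $\tau$ at which $Z$ exits or $R^i$ reaches
$$\overline R=\exp\big((1-\lambda)\kappa/\sigma^2\big),$$
whichever comes first. We put $\tau=t$ outside $A_i$, and also when $\kappa=0$.

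On $A_i$ and after $\tau$, the player starts the chain of $\pi^N$ from the rounded current positions. He drives each $y_j$ by $\alpha^j$ and plays the optimal reply. Since $B$ is a $\mathbb Q^i$-Brownian motion, Lemma 3.1, (3.1) and Proposition 2.3 bound his conditional remaining cost by
$$\Pi_\tau(X^i_\tau,\mu^N_\tau)+C(\sigma+N^{-1/2}).\tag{3.6}$$

Given the independent randomization, this deviation is a closed-loop strategy. So its expected gain is at most $\varepsilon_i[\alpha]$. For $\kappa=0$ this proves the proposition. From now on, $\kappa>0$.

*Step 2: the likelihood ratio.* For $t\le s\le\tau$, and with $\widetilde W^i$ a $\mathbb Q^i$-Brownian motion,
$$\sigma^2\log R^i_s=\frac{(1-\lambda)^2}2\int_t^s|b-\alpha^i|^2dr+\sigma\int_t^s(\beta-\alpha^i)\cdot d\widetilde W^i.$$
By (3.1), the right side is at most $(1-\lambda)^2K/n$ plus a martingale with variance at most $C(n^{-1}+\sigma^2)$. Doob's inequality gives
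$$\mathbb Q^i(R^i_\tau=\overline R)\le C_\lambda(n^{-1}+\sigma^2).\tag{3.7}$$

*Step 3: the influence of one player.* By martingale representation under $\mathbb P$, the martingales in (3.2) satisfy
$$d\mathsf M(z)=\sum_{j=1}^N\eta^j(z)\cdot dW^j+\eta^0(z)\cdot dB.$$
Put $|\eta^j|^2=\sum_z|\eta^j(z)|^2$. The number of these martingales and their bounds do not depend on $N$, so $\sum_j\mathbb E\int_0^T|\eta^j|^2ds\le C_n$.

Under $\mathbb Q^i$, the integral $\int_t^\tau d\mathsf M_s(Z_{s-})$ has mean
$$I_i=\sigma^{-1}\,\mathbb E\int_t^\tau R^i_s\,\eta^i_s(Z_s)\cdot(\beta_s-\alpha^i_s)\,ds.$$
We have $\mathbb E(R^i_{s\wedge\tau})^2\le\overline R\,\mathbb ER^i_{s\wedge\tau}=\overline R$. The Cauchy–Schwarz inequality therefore gives
$$\frac1N\sum_i|I_i|\le\frac{C_n}\sigma\Big(\frac{\overline R}N\Big)^{1/2}.\tag{3.8}$$
This tends to zero, because $\overline R\le N^{1-\lambda+o(1)}$ and $\sigma^{-2}=O(\log N)$.

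*Step 4: conclusion.* Formula (3.2) under the optimal reply yields
$$\mathbb E^{\mathbb Q^i}\Big[\mathbf 1_{A_i}\Big(v^{N,n}_\tau(Z_\tau)+\int_t^\tau L_s(x_s,m^N_s,b_s)ds\Big)\Big]\le\mathbb E\big[\mathbf 1_{A_i}v^{N,n}_t(X^i_t,K)\big]+I_i.$$
Outside the event in (3.7), $v^{N,n}_\tau(Z_\tau)=\Pi_\tau(x_\tau,\mu^N_\tau)$. On $[t,\tau]$, the chain approximates the real game in three respects:

- $|\beta-b|\le D\lambda$;
- the true empirical measure is within $D/N$ of $m^N$;
- $\sup|X^i-x|$ has mean at most $C(\lambda+n^{-1/2}+\sigma)$.

Together with (3.6), this shows that the deviation gains at least
$$\mathbb E\big[\mathbf 1_{A_i}(\mathcal J^i_t-v^{N,n}_t(X^i_t,K))\big]-|I_i|-C\lambda-C_\lambda n^{-1/2}-o(1),$$
uniformly in $i$ and $t$. Average over $i$ and use (3.8). ∎

#### Proof of Theorem 2.6 (Limit Theorem)

If $\kappa=\infty$, we may replace it by $\kappa_c$, by Proposition 2.4(ii). So let $\kappa<\infty$.

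*Compactness.* Put $Q^i=\delta_{(m^N_t,\alpha^i_t)}dt$ and $\rho^N=\frac1N\sum_i\delta_{(\xi^i,Q^i)}$. Let $I$ be an independent uniform index, and consider
$$\big(B,\ \mu^N,\ \delta_{m^N_t}dt,\ \rho^N,\ (v^{N,n})_{n\ge1},\ \xi^I,\ Q^I\big).$$
The flow $\mu^N$ is within $\frac\sigma N\sum_i\|W^i\|_\infty$ of a $C$-Lipschitz flow, so it is tight.

For $k\ge1$, the process $v^{N,n}(x,k)$ is bounded, and it is the sum of a martingale and a $C_n$-Lipschitz process. Therefore
$$\mathbb E\int_0^{T-\theta}|v^{N,n}_{s+\theta}(x,k)-v^{N,n}_s(x,k)|^2ds\le C_n\theta.$$
This bounds its $H^{1/4}(0,T)$ norm in mean square, so it is tight in $L^2(0,T)$. The level $k=0$ is a continuous function of $(B,\mu^N)$. The law of $B$ is fixed, and the other variables take values in compact spaces.

Let $(B,\mu,\Lambda,\rho,(v^n),\xi,Q)$ be a limit in law. Let $\mathcal G_t$ be generated by the restrictions of $(B,\mu,\Lambda,(v^n))$ to $[0,t]$, and by the image of $\rho$ under restriction to $[0,t]$. Obtain $\mathcal F_t$ by adding $\xi$ and $Q|_{[0,t]}$.

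*The limit is a control rule.* The increments of $B$ after $t$ are independent of $\mathcal H_t$, so $B$ is a $\mathbb G$-Brownian motion. The identity $\mathcal L(\xi^I,Q^I|\mathcal H_T)=\rho^N$ passes to the limit as $\mathcal L(\xi,Q|\mathcal G_T)=\rho$. This implies the conditional independence in Definition 2.2.

For continuous $\psi$, the analogue of (2.1) holds exactly for $(X^I,Q^I)$ given $\mathcal H_T$. Since $X^i=\xi^i+\int\alpha^i+\sigma W^i$, it passes to the limit. The same argument identifies $\mu_t$ with $\mathcal L(X_t|\mathcal G_T)$. The law of large numbers gives $\mu_0=\nu$.

*The limit $v^n$ solves (2.3).* Fix $(x,k)$ with $k\ge1$, and let $F_s=\int H_s(v^n_s,x,k,m)\Lambda_s(dm)$. Let $t<t'$, and let $\phi$ be a bounded continuous function of the variables generating $\mathcal G_t$. The identity
$$\mathbb E\Big[\phi\int_t^{t'}\Big(v^n_s(x,k)-g_T(x,\mu_T)-\int_s^TF_r\,dr\Big)ds\Big]=0$$
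holds for each $N$. It passes to the limit, because $H$ is Lipschitz in $v$ and continuous in $(B_s,m)$.

Choose a predictable version of $v^n$ by differentiating its time integral from the left. The processes $\phi\mathbf 1_{(t,t']}$ generate the predictable $\sigma$-field up to null sets, so (2.3) holds for almost every $s$ with $\mathcal G_{s-}$ in place of $\mathcal G_s$. A martingale has only countably many jumps, so it also holds with $\mathcal G_s$. By Gronwall's lemma, $v^n$ coincides almost everywhere with the solution of (2.3).

*The inequality.* Now let $\phi\in[0,1]$ be a continuous function of the variables generating $\mathcal F_t$. Proposition 3.2 gives
$$\mathbb E\Big[\phi\int_t^{t'}\big(\mathcal J_s-v^n_s(X_s,\lceil n\kappa\rceil)\big)ds\Big]\le C\lambda+C_\lambda n^{-1/2}.$$
Let $n\to\infty$ and then $\lambda\to0$. The measure $(\mathcal J_s-V^\kappa_s(X_s))\,ds\,d\mathbb P$ is then non-positive on predictable sets. As above, this gives (2.4) for almost every $s$. ∎

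### 3.3 The converse limit result

**Strategy of the proof.** The players follow independent copies of the control rule. A player who leaves his path is put on probation, where he receives the optimal prescription of the disobedience game. Many innocent players may be on probation, but they form a vanishing fraction. The population reacts only when someone's measured disobedience exceeds $\kappa$. With high probability this happens to no innocent player.

We first allow public signals. That is, $\mathbb H$ may be any filtration for which the $\xi^i$ are $\mathcal H_0$-measurable and $(\overline W,B)$ is a $\mathbb P^0$-Brownian motion. Lemma A.1 removes the signals afterwards.

Fix a $\kappa$-solution. By the tower property, we may assume that $\mathbb F$ is generated by $\mathbb G$, by $(\xi,Q)$, and by an independent uniform variable $\vartheta$ known at time $0$.

#### 3.3.1 Approximation by strict controls

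**Lemma 3.3.** Let $T/\delta$ be an integer. There are a $\mathbb G$-adapted step process $\widehat m$ with values in $M$ and at most $C_\delta$ jumps, and an $\mathbb F$-progressive control $\gamma$, with the following properties. Put $\widehat X=\xi+\int_0^\cdot\gamma\,ds$.

(a) $\|\widehat X-X\|_\infty\le C\delta$, and $\mathcal W(\mathcal L(\widehat X_t,\gamma_t|\mathcal G_T),\widehat m_t)\le C\delta$ for $t\in[\delta,T)$.

(b) As $\delta\to0$, $\delta_{(\widehat m_t,\gamma_t)}dt\to Q$ almost surely.

(c) Let $\widehat{\mathcal J}_t=\int_t^TL_s(\widehat X_s,\widehat m_s,\gamma_s)ds+g_T(\widehat X_T,\mu_T)$, and let $\widehat v^n$ solve (2.3) with $\delta_{\widehat m}$ in place of $\Lambda$. For fixed $t,n,x,k$, we have $\widehat{\mathcal J}_t\to\mathcal J_t$ and $\widehat v^n_t(x,k)\to v^n_t(x,k)$ in $L^1$.

*Proof.* Partition $M$ into finitely many Borel sets $M_j$ of diameter at most $\delta$, and pick $m_j\in M_j$. Put $I_k=[k\delta,(k+1)\delta)$ and
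$$l_{kj}=\int_{I_k}\Lambda_s(M_j)ds,\qquad p_{kj}=l_{kj}^{-1}\int_{I_k}Q_s(M_j\times\cdot)ds\quad\text{if }l_{kj}>0.$$
Let $\Phi:\mathcal P(U)\times[0,1]\to U$ be a Borel map such that $\Phi(p,\cdot)$ sends Lebesgue measure to $p$, as in [2].

Cut $I_{k+1}$ into consecutive intervals $I_{kj}$ of lengths $l_{kj}$. On $I_{kj}$, put
$$\widehat m_t=m_j,\qquad\gamma_t=\Phi\big(p_{kj},\ \vartheta+(t-\inf I_{kj})/l_{kj}\bmod 1\big).$$
On $I_0$, use constants.

The occupation measure of $\gamma$ on $I_{kj}$ is $l_{kj}p_{kj}$. This gives (b) and the first bound in (a). For fixed $t\in I_{kj}$, averaging over $\vartheta$ gives $\gamma_t$ the law $p_{kj}$. So for $1$-Lipschitz $\psi$, (2.1) gives
$$\mathbb E[\psi(\widehat X_t,\gamma_t)|\mathcal G_T]=l_{kj}^{-1}\int_{I_k}\!\int_{M_j}\langle\psi,m\rangle\Lambda_s(dm)ds+O(\delta)=\langle\psi,m_j\rangle+O(\delta).$$
This completes (a).

The convergence of $\widehat{\mathcal J}$ follows from (b). By (b) again,
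$$\sup_t\Big|\int_t^T\!\!\int H_s(v^n_s,x,k,m)(\delta_{\widehat m_s}-\Lambda_s)(dm)ds\Big|\to0$$
almost surely and boundedly. Gronwall's lemma gives the convergence of $\widehat v^n$. ∎

#### 3.3.2 Proof of Theorem 2.7 (Converse Limit Theorem)

*Step 1: parameters.* Fix $\epsilon>0$. We make the following choices in order. None depends on $N$.

1. If $0<\kappa<\infty$, choose $\kappa<\kappa'<\kappa''$ with $V^{\kappa''}\ge V^\kappa-\epsilon$. Otherwise put $\kappa''=\kappa$.

2. Choose $n\ge\epsilon^{-2}$ such that $|v^n(\cdot,K)-V^{\kappa''}|\le\epsilon$, where $K=\lceil n\kappa''\rceil$. If $0<\kappa<\infty$, require also $n(\kappa''-\kappa')^2\ge1/\epsilon$.

3. Choose $p\ge\epsilon^{-2}$ such that $\mathbb E\sup_{t,x,y}|\pi^p_t(x,y)-\Pi_t(x,\mu_y)|\le\epsilon$. Require also that the measures $\mu_y$, $y\in(\mathbb T_p)^p$, be $\epsilon$-dense in $\mathcal P(\mathbb T)$.

4. Choose a finite set $\mathcal T\subset(0,T)$ of *inspection times* at which (2.4) holds, cutting $[0,T]$ into intervals of length at most $\epsilon$.

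5. Write $[x]$ for a nearest point of $\mathbb T_n$ and $\widehat v=\widehat v^n$. By Lemma 3.3, choose $\delta\le\epsilon$ such that
$$\mathbb E\max_{t\in\mathcal T}\big(\mathbb E[\widehat{\mathcal J}_t|\mathcal F_t]-\widehat v_t([\widehat X_t],K)\big)^+\le C\epsilon,\tag{3.9}$$
and such that $\delta_{\widehat m_t}dt$ is within $\epsilon$ of $\Lambda$ in mean.

6. Let $\varpi(\eta)$ be the supremum of
$$\int_0^t\big(L_s(\widehat X_s,\widehat m_s,\gamma_s)-L_s(\widehat X_s,\widehat m_s,\beta_s)\big)ds$$
over all $t$ and all $U$-valued functions $\beta$ with $\sup_{s\le t}|\int_0^s(\beta-\gamma)dr|<2\eta$. As $\eta\to0$, such functions, extended by $\gamma$ after $t$, converge weakly to $\gamma$. The integral is weakly lower semicontinuous because $L$ is convex, so $\varpi(\eta)\to0$ almost surely. Choose $\eta\le\epsilon$ with $\mathbb E\varpi(\eta)\le\epsilon$.

7. Finally choose $\theta\le\epsilon$ such that $r(\theta)\le\epsilon$, where
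$$r(\theta)=C_{n,K,p}\Big(\theta+\mathbb E\int_0^T\Big[1\wedge\operatorname*{osc}_{[s-2\theta,s]}(\widehat v,\pi^p,B)+\mathbf 1_{\{\widehat m\text{ jumps in }[s-2\theta,s]\}}\Big]ds\Big).$$
Here $\widehat v$ is restricted to the finitely many states accessible from level $K$. The constant is a large multiple of the Lipschitz constants and jump rates of the two schemes. All the processes involved are càdlàg, so $r(\theta)\to0$ as $\theta\to0$.

*Step 2: the profile.* Take $N$ copies $(\xi^i,Q^i,\vartheta^i)$ which are independent given $\mathcal G_T$, with associated $\mathbb F^i,\gamma^i,\widehat X^i,\widehat{\mathcal J}^i$. Add independent Brownian motions $\overline W^i$ and independent Poisson measures. Let $\mathbb H$ be the filtration generated by $\mathbb G$ and all these objects.

Given $\mathcal F^i_T$, the law of the other copies up to time $t$ is $\mathcal G_t$-measurable. Hence $\mathbb F^i$-martingales and $\mathbb G$-martingales are $\mathbb H$-martingales. The densities of the game are driven by $\overline W$ alone. So this property holds under every profile, and the joint law of the environment, the copies and the Poisson measures does not depend on the profile.

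From a given stopping time, cut time into consecutive *windows* of length $\theta$. The *measured velocity* $b^j_w$ of player $j$ on window $w$ is the projection onto $U$ of his increment over $w$ divided by $\theta$. The profile has three regimes.

*Normal play.* Player $j$ plays $\gamma^j$ until the first time $t\in\mathcal T$ at which $\sup_{s\le t}|X^j_s-\widehat X^j_s|>\eta$. Call this time $\rho_j$, with $\rho_j=T$ if there is none.

*Probation.* At $\rho_j<T$, start windows and a chain $Z^j$ at $([\widehat X^j_{\rho_j}],K)$.

- On window $w$, the player plays the constant $a^j_w$. This is the optimal prescription computed from $(\widehat v,B,\widehat m,Z^j)$ at the start of $w$.
- During window $w+1$, the chain is driven by $(a^j_w,b^j_w)$. During window $0$ it is driven by $(a^j_0,a^j_0)$. It never surrenders.
- The *measured energy* is $E^j=\frac\theta2\sum_w|b^j_w-a^j_w|^2$, summed over completed windows.

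If $E^j\ge\kappa'$ when the counter reaches $0$, an *alarm* is raised against $j$. If the counter reaches $0$ with $E^j<\kappa'$, the player plays a fixed point of $U$ from then on. For $\kappa=0$, the alarm is raised at $\rho_j<T$ itself. For $\kappa=\infty$ there is no alarm.

*Punishment.* Let $\tau$ be the first alarm time, or $T$ if there is none. Let $j$ be the accused player, with ties broken by index. Choose $y\in(\mathbb T_p)^p$ with $\mathcal W(\mu_y,\mu^N_\tau)\le\epsilon$. Assign the $N$ players to the $p$ labels by a map attaining $\Delta((X^l_\tau)_{l\le N},y)$. Start new windows, and start the chain of $\pi^p$ from $y$ and the rounded position of $j$.

On each window, every player uses the optimal control of his label, computed at the start of the window. One window later, the chain is driven by these controls and by the measured velocity of $j$.

*Step 3: innocent players.* Fix $i$ and any strategy $\beta$ of player $i$, and let the others follow the profile. All estimates below hold for large $N$, uniformly in $i$ and $\beta$.

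Let $j\ne i$. Before $\tau$, on each window of his probation, $|b^j_w-a^j_w|\le\sigma_N|\Delta_wW^j|/\theta$. So $E^j$ is bounded by $\sigma_N^2/2$ times a chi-square variable with $d\lceil T/\theta\rceil$ degrees of freedom. If $0<\kappa<\kappa_1<\kappa'$, this gives
$$\mathbb P(E^j\ge\kappa')\le C_{\theta,\kappa_1,\kappa'}\,e^{-\kappa_1/\sigma_N^2}=o(1/N).$$
If $\kappa=0$, then $\mathbb P(\sigma_N\|W^j\|_\infty>\eta)=o(1/N)$. In all cases, the probability that some $j\neq i$ is accused tends to zero. Costs are bounded, so this event contributes $o(1)$ below.

Before $\tau$, a player $j\neq i$ leaves normal play only if $\sigma_N\|W^j\|_\infty>\eta$. The expected fraction of such players tends to zero. The conditional law of large numbers, the Lipschitz bound on the paths $\widehat X^j$ and Lemma 3.3(a) then give
$$\mathbb E\Big[\int_0^\tau\mathcal W(m^N_s,\widehat m_s)ds+\sup_{s\le\tau}\mathcal W(\mu^N_s,\mu_s)\Big]\le C\epsilon.\tag{3.10}$$

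If player $i$ also follows the profile, then with probability tending to one there is no alarm and he stays in normal play. His cost is then at most $\mathbb E\widehat{\mathcal J}_0+C\epsilon$. The outcome is within $C\epsilon$ of $\mathrm P$ in the bounded Lipschitz distance.

*Step 4: the deviator.* We bound his cost from below in each regime. Write $\rho=\rho_i$.

*Probation.* Let $\tau'$ be the minimum of $\tau$ and the exit time of $Z^i=(x,k)$. Suppose that $Z^i$ and $\widehat m$ do not jump in $[s-2\theta,s]$. Then the prescription driving the chain at time $s$ is optimal, up to a constant times the oscillation of $(\widehat v,B)$ on that interval. The surrender term of $H$ is non-positive. So (3.2) shows that the drift of $\widehat v(Z^i)+\int L$ is non-negative up to an error whose integral has mean at most $r(\theta)$. Here $L$ is evaluated at $x_s$, $\widehat m_s$ and the delayed measured velocity.

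We now pass from the chain to the player. The average $\bar\beta_w$ of $\beta$ on a window lies in $U$, so
$$|\bar\beta_w-b^i_w|\le\sigma_N|\Delta_wW^i|/\theta.$$
The previous inspection was passed, so $|X^i_\rho-\widehat X^i_\rho|\le C\epsilon+2\sigma_N\|W^i\|_\infty$. With (3.1), this gives $\mathbb E\sup_{[\rho,\tau']}|x-X^i|\le C\epsilon$.

Freeze $(B,x,\widehat m)$ on each pair of consecutive windows, at a total expected cost $Cr(\theta)$. By Jensen's inequality, the running cost of $\beta$ on window $w$ is then at least that of $\bar\beta_w$ on window $w+1$. Using also (3.10),
$$\mathbb E\Big[\mathbf 1_{\rho<\tau}\Big(\int_\rho^{\tau'}L_s(X^i_s,m^N_s,\beta_s)ds+\widehat v_{\tau'}(Z^i_{\tau'})-\widehat v_\rho([\widehat X^i_\rho],K)\Big)\Big]\ge-C\epsilon.\tag{3.11}$$

Let $0<\kappa<\infty$. When the counter reaches $0$, it has made $K\ge n\kappa''$ unit jumps, while the energy which has driven it is at most $E^i$. By (3.1), the probability that this happens with $E^i<\kappa'$ is at most $C/(n(\kappa''-\kappa')^2)\le C\epsilon$. So, for every $\kappa>0$ and outside an event of probability $C\epsilon$, probation ends in one of two ways:

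- $\tau'=T$ and $\widehat v_{\tau'}(Z^i_{\tau'})=g_T(x_T,\mu_T)$;
- player $i$ is accused at $\tau'=\tau$, and $\widehat v_{\tau'}(Z^i_{\tau'})=\Pi_\tau(x_\tau,\mu_\tau)$.

For $\kappa=0$ there is no probation, and $\widehat v_\rho(\cdot,K)=\Pi_\rho(\cdot,\mu_\rho)$.

*Punishment.* Apply the same delay and Jensen argument to the chain of $\pi^p$. By (3.1) and (3.3), the empirical distribution of the real states and controls is within $C\epsilon$ in mean of that of the labels. So, on the event that $i$ is accused, his expected cost after $\tau$ is at least the expectation of $\pi^p_\tau$ at the initial state of the chain, minus $C\epsilon$. By the choice of $p$ and by (3.10), we may replace this value by $\Pi_\tau(X^i_\tau,\mu_\tau)$, at a further cost $C\epsilon$.

Combining this with (3.11), his expected cost after $\rho$ on $\{\rho<T\}$ is at least
$$\mathbb E\big[\mathbf 1_{\rho<T}\,\widehat v_\rho([\widehat X^i_\rho],K)\big]-C\epsilon\ \ge\ \mathbb E\big[\mathbf 1_{\rho<T}\widehat{\mathcal J}^i_\rho\big]-C\epsilon.\tag{3.12}$$
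The last inequality is (3.9). Indeed $\rho$ is an $\mathbb H$-stopping time with values in $\mathcal T\cup\{T\}$, and $\mathbb E[\widehat{\mathcal J}^i_t|\mathcal H_t]=\mathbb E[\widehat{\mathcal J}^i_t|\mathcal F^i_t]$.

*Normal play.* Up to the last inspection before $\rho$, we have $|X^i-\widehat X^i|\le\eta$. With probability tending to one, this implies $|\int_0^\cdot(\beta-\gamma^i)ds|<2\eta$ on that interval. The remaining time until $\rho$ is at most $\epsilon$. By the choice of $\eta$ and by (3.10), his expected running cost before $\rho$ is at least
$$\mathbb E\int_0^\rho L_s(\widehat X^i_s,\widehat m_s,\gamma^i_s)ds-C\epsilon.$$
On $\{\rho=T\}$, his terminal cost is within $C\epsilon$ in mean of $\widehat{\mathcal J}^i_T$.

*Step 5: conclusion.* Adding these bounds to (3.12), every deviation costs at least $\mathbb E\widehat{\mathcal J}_0-C\epsilon$. By Step 3, all regrets are at most $C\epsilon$ for large $N$, and the outcome is within $C\epsilon$ of $\mathrm P$. Lemma A.1 gives closed-loop profiles without signals which satisfy the same bounds, with a larger constant. Letting $\epsilon\to0$ slowly with $N$ completes the proof. ∎

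## 4 Proof of Theorem 2.9 (Critical noise)

*Proof of Proposition 2.10.* Put $r=T-t$ and $h_t=\int_t^T\chi(z_s)ds$, so that $\mathcal J_t=h_t+\int_t^Tz_sds$. The opponents can all play $a_1$, hence $\Pi_t\ge r\chi(1)\ge h_t+r$. For $\kappa=0$, both (2.4) and (2.5) therefore always hold.

Let $\kappa>0$. It suffices to prove that
$$V^\kappa_t=h_t+\big(r-\sqrt{2\kappa r}/D\big)^+ .$$

For the lower bound, prescribe $a_1$ against the optimal reply $b$, and let $\tau$ be the exit time. By (3.1), $\frac12\mathbb E\int_t^\tau|b-a_1|^2ds\le\kappa+1/n$. Since $1-u(b)\le|b-a_1|/D$, the Cauchy–Schwarz inequality gives
$$\mathbb E\int_t^\tau(1-u(b))ds\le\min\big(r,\sqrt{2(\kappa+1/n)r}/D\big).$$
The total cost, including the payment at $\tau$, is at least $h_t+r-\int_t^\tau(1-u(b))ds$. Lemma 3.1 gives the lower bound.

For the upper bound, take $\kappa_1<\kappa$ and put $\lambda=\min(1,\sqrt{2\kappa_1/r}/D)$. Answer the optimal prescription $a$ by $b=a+\lambda(a_0-a)$, without surrender. Then $u(b)\le1-\lambda$. The energy is at most $\kappa_1$, so the counter stays positive with probability tending to one. Hence $V^\kappa_t\le h_t+(1-\lambda)r$. Let $\kappa_1\uparrow\kappa$. ∎

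*Proof of Theorem 2.9.* (i) Since $\mathbb G$-martingales are $\mathbb F$-martingales, the proof of Proposition 2.4(ii) gives
$$V^\infty_t(x)\le\mathbb E[\mathcal J^b_t(x)|\mathcal F_t]$$
for every $\mathbb F$-progressive $b$. An $\infty$-solution therefore satisfies, for almost every $t$,
$$\mathbb E\mathcal J_t\le\mathbb E\mathcal J^b_t(X_t)\le\mathbb E\mathcal J^b_0(\xi)+Ct.$$
Letting $t\to0$ shows that it is an MFG solution.

Conversely, take an MFG solution and fix $t$. Before $t$, use the barycentre $b(s,m)$ of $Q_s(da|m)$. This leaves $X$ unchanged and, by convexity, does not increase the cost. After $t$, use a nearly optimal control for $V^\infty_t$ from a lattice point close to $X_t$. Optimality gives $\mathbb E\mathcal J_t\le\mathbb EV^\infty_t(X_t)$. The barycentre also shows that $\mathbb E[\mathcal J_t|\mathcal F_t]\ge V^\infty_t(X_t)$. So equality holds, and the rule is an $\infty$-solution.

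By Proposition 2.4, $\mathcal S_\kappa$ is non-increasing on $[0,\infty)$, and $\mathcal S_\kappa\subset\mathcal S_\infty$ for $\kappa\ge\kappa_c$. It remains to show that $\mathcal S_\infty\subset\mathcal S_\kappa$ for $0<\kappa<\infty$. Take $\sigma_N^2=\kappa/\log N$. Theorem 2.7 with parameter $\infty$ approximates any element of $\mathcal S_\infty$ by approximate equilibria. Theorem 2.6 then places that element in $\mathcal S_\kappa$.

(ii) Take $\chi(z)=2z$ in Section 2.4. For $\kappa<\kappa_c$, put $r_0=2\kappa/D^2<T$ and $z=\frac12\mathbf 1_{[0,T-r_0]}$. Condition (2.5) holds, because $r-\sqrt{r_0r}\ge(r-r_0)/2$.

For any larger parameter, (2.5) fails at times slightly before $T-r_0$. Every control rule with the same law of $(\mu,\Lambda,B)$ has the same $\mathcal J_t$, by (2.1). It also has the same values $V^\kappa$, $\kappa>0$, since their computation did not use the filtration. So this law belongs to $\mathcal S_\kappa$ and to no $\mathcal S_{\kappa'}$ with $\kappa'>\kappa$.

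(iii) If $\liminf\sigma_N^2\log N\ge\kappa_c$, apply Theorem 2.6 and (i). Otherwise there are $\kappa<\kappa_c$ and a subsequence along which $\sigma_N^2\log N\le\kappa$. Along it, Theorem 2.7 approximates the law found in (ii), which is not that of an MFG solution. For the other values of $N$, let everybody play $a_0$; the regrets are then at most $C/N$. ∎

## A Removing the public signals

Short Brownian increments are also used as a source of randomness in [7], where they are taken from the common noise.

**Lemma A.1.** Fix $N$ and a profile $\alpha$ of a game with public signals. There are closed-loop profiles $\alpha^k$ without signals such that $\mathrm P^N[\alpha^k]\to\mathrm P^N[\alpha]$ and $\limsup_k\varepsilon_i[\alpha^k]\le\varepsilon_i[\alpha]$ for every $i$.

*Proof.* Write $\mathbf W=(\overline W,B)$ and $\xi=(\xi^i)_i$. The controls are bounded and $N,\sigma_N$ are fixed. So the density, in $L^1$, and the costs are uniformly continuous functions of the profile in $L^2(dt\otimes\mathbb P^0)$. Hence regrets and outcomes are continuous as well.

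We may therefore assume that $\alpha=\mathbf a_l$ on $(t_l,t_{l+1}]$ for a finite grid, where $\mathbf a_0$ is deterministic and $\mathbf a_l$ is $\mathcal H_{t_l}$-measurable with finitely many values. Replacing $\mathbb H$ by the filtration of $(\xi,\mathbf W,\alpha)$ does not increase the regrets.

The increments of $\mathbf W$ after $t_l$ are independent of $\mathcal H_{t_l}$. So we obtain the same joint law by drawing $\mathbf a_l$ from its conditional law given $(\xi,\mathbf W_{\cdot\wedge t_l},\mathbf a_0,\dots,\mathbf a_{l-1})$. We do this by the quantile method, with independent uniform variables $\upsilon_l$.

Revealing $\upsilon_l$ at time $t_l$ adds only its relative position in the selected quantile interval. These positions are independent of $(\xi,\mathbf W,\alpha)$, and independent randomization does not improve a best reply. The regrets are thus unchanged. After one more $L^2$ approximation,
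$$\mathbf a_l=F_l(\xi,\mathbf W_{\cdot\wedge t_l},\upsilon_1,\dots,\upsilon_l),$$
with $F_l$ continuous and $U^N$-valued.

Put $O=\bigcup_l(t_l-\varsigma,t_l]$ and $\mathbf W^\varsigma=\int_0^\cdot\mathbf 1_{O^c}\,d\mathbf W$. Define a truncated game by replacing $\mathbf W$ with $\mathbf W^\varsigma$ in the $F_l$, in the costs and in the stochastic exponential, and by dropping the running cost on $O$. As $\varsigma\to0$, this changes the outcome and the costs by $o(1)$, uniformly over deviations.

In the truncated game, actions on $O$ are irrelevant. The increments of $\mathbf W$ on $O$ are independent of $(\xi,\mathbf W^\varsigma)$. We may therefore take for $\upsilon_l$ the standard Gaussian distribution function evaluated at the first coordinate of
$$(\overline W^1_{t_l}-\overline W^1_{t_l-\varsigma})/\sqrt\varsigma.$$
With either choice of the $\upsilon_l$, the information at times outside $O$ consists of the past of $(\xi,\mathbf W^\varsigma,\upsilon)$ and of independent randomization. So the truncated regrets and outcome are the same for both choices.

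The resulting profile is adapted to $(X^1,\dots,X^N,B)$. Undoing the truncation in the costs and in the density produces one more $o(1)$ error. ∎
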